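\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{known}{Theorem}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\isom}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ev}{Ev}
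\title[A finite-step solvable pro-$\ell$ anabelian theorem]{A Finite-Step Solvable Pro-$\ell$ Version of Grothendieck's Anabelian Conjecture for Affine Hyperbolic Curves over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix one prime $\ell$ different from the characteristic. We prove that every Frobenius-preserving isomorphism between the geometrically $m$-step solvable pro-$\ell$ fundamental groups of affine hyperbolic curves over finite fields comes from an isomorphism of the curves, provided that $m\ge4$. For curves with at least three cusps $m\ge3$ suffices, and this bound is sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $U$ be a hyperbolic curve over a finite field $k$ of characteristic $p$, with smooth compactification $X$. A bar denotes base change to an algebraic closure $\F$ of $k$, and the points of $\overline X-\overline U$ are called cusps. Each characteristic quotient $\Delta_U$ of $\pi_1(\overline U)$ gives an extension
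\[1\to\Delta_U\to\Pi_U\to G_k\to1\]
and a covering $\tilde U\to U$ with group $\Pi_U$. One would like to know how small $\Delta_U$ can be if $\Pi_U$ is still to determine $U$.

\begin{known}[Tamagawa, Mochizuki, Sa\"\i di--Tamagawa]
Let $U,V$ be hyperbolic curves over finite fields. Take for $\Delta$ either the whole geometric fundamental group or its maximal prime-to-$p$ quotient. Then every isomorphism $\Pi_U\isom\Pi_V$ is induced by a unique isomorphism $\tilde U\isom\tilde V$ lying over an isomorphism $U\isom V$.
\end{known}

The first case is in \cite{T1} and \cite{Mo}, and the second is the main theorem of \cite{ST1}. The result has since been refined in two directions. In \cite{ST2}, $\Delta$ is replaced by its pro-$\Sigma$ quotient for a set of primes $\Sigma$ that is large relative to the curve; such sets are infinite. Yamaguchi treated the $m$-step solvable quotients of the tame groups of affine curves \cite{Y1}. Using \cite{CDH}, he has recently shown that the metabelian quotient determines a hyperbolic curve not of type $(1,1)$ \cite[Theorem 2.7]{Y2}. There the commutator subgroup may be made pro-$\ell$, but the abelianization is kept at all primes. The case of a single prime was raised in \cite[Question 2]{ST1}. We consider a stronger form of that problem.

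\begin{question}
Is there such a theorem in which $\Delta$ is both pro-$\ell$ and solvable of bounded derived length?
\end{question}

Fix a prime $\ell\ne p$. For $1\le m\le\infty$, let $\Delta_U^m$ be the maximal pro-$\ell$ quotient of $\pi_1(\overline U)$ of derived length at most $m$, and define $\Pi_U^m$ and $\tilde U^m$ accordingly. An isomorphism of such extensions is \emph{Frobenius-preserving} if it matches the Frobenius elements of the two base fields. Our main result is the following (cf. Theorem \ref{thm}).

\begin{main}[A Finite-Step Solvable Pro-$\ell$ Version of Grothendieck's Anabelian Conjecture]\label{A}
Let $U,V$ be affine hyperbolic curves over finite fields of characteristics different from $\ell$. Let $m\ge3$ if $U$ has at least three cusps, and $m\ge4$ otherwise. Let $\alpha:\Pi_U^m\isom\Pi_V^m$ be an isomorphism of profinite groups.

{\rm(i)} $\alpha$ maps $\Delta_U^m$ onto $\Delta_V^m$, and this restriction is induced by a commutative diagram of schemes
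\[\begin{CD}\tilde U^m@>{\sim}>>\tilde V^m\\@VVV@VVV\\\overline U@>{\sim}>>\overline V.\end{CD}\]
Two such diagrams with the same effect on the constant fields coincide.

{\rm(ii)} If $\alpha$ is Frobenius-preserving, the diagram descends to an isomorphism $U\isom V$ and induces $\alpha$ on all of $\Pi_U^m$.
\end{main}

The hypothesis in (ii) is necessary. If $G_k$ acts trivially on $\Delta_U^1/\ell$, then $\Pi_U^m$ is the product of a pro-$\ell$ group and $\prod_{\ell'\ne\ell}\Z_{\ell'}$, so a constant extension of degree prime to $\ell$ does not change the abstract group. The central factor also explains the form of the uniqueness assertion. The number $3$ cannot be lowered (cf. Proposition \ref{counter}):

\begin{main}\label{B}
Let $\ell\ge5$, $p\equiv-1\pmod\ell$, and $U=\mathbb P^1_{\F_p}-\{0,1,\infty\}$. Then $\Pi_U^2$ has a Frobenius-preserving automorphism whose restriction to $\Delta_U^2$ is not induced by any automorphism of the scheme $\overline U$.
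\end{main}

We do not know whether $m=3$ suffices for curves with one or two cusps, or whether any finite $m$ suffices for proper curves. For $m=\infty$, Mochizuki's cuspidalization theorem reduces the proper case to Theorem \ref{A}. In this way Theorem \ref{A} implies the prime-to-$p$ theorem above (Corollary \ref{cor}).

The earlier proofs recover the closed points, and then use the groups $k(x)^\times$ or the points of a Jacobian. One prime sees too little of these groups, and we do not recover closed points at all. We use the product of the $p$-adic unit roots of the $L$-function of a character of $\ell$-power order. Modulo $p$, this is a product of values of theta functions of the kind introduced by Raynaud \cite{Ra} and Tamagawa \cite{T2}, taken along a Frobenius orbit. As the ramification of the character varies in a two-dimensional torus, these products become periods of Siegel units. A theorem of Vaserstein and an argument of Kubert then turn products over long orbits into one relation of fixed length among theta divisors. Moving cusps by an inertia element separates the terms of this relation, and Fourier--Mukai inversion gives the curve.

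In \S1 we collect the group-theoretic invariants that we need. In \S2 we study theta divisors on curves with few cusps. In \S3 we prove the main results, granting Proposition \ref{orbit}. That proposition, which concerns only step functions on a torus, is proved in \S4.

\section{Characterization of Inertia Groups and Unit Roots}

Let $U,V$ be affine hyperbolic curves over the same finite field $k\subset\F$. A \emph{covering} of $U$ means a covering of $\overline U$ defined by an open subgroup of $\Delta_U^\infty$. Enlarge $k$ so that $G_k$ acts trivially on $\mu_{\ell^2}$, on the cusps, and on $\Delta^1/\ell$, for both curves. The outer action of $G_k$ on $\Delta^\infty$ then factors through a pro-$\ell$ group. So all coverings, their covering transformations, their cusps, and the $\ell$-power torsion points of their Jacobians are defined over the $\Z_\ell$-extension $k_\infty$ of $k$. We use these models throughout.

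\begin{definition}
An isomorphism $\alpha:\Delta_U^m\isom\Delta_V^m$ is \emph{admissible} if it intertwines the outer actions of some open subgroup of $G_k$.
\end{definition}

Such an $\alpha$ induces admissible isomorphisms $\Delta_{U'}^{m-1}\isom\Delta_{V'}^{m-1}$ for corresponding abelian coverings. A \emph{character} of $U$ is an element $\chi$ of $\Hom(\Delta_U^1,\mu_{\ell^\infty}(\F))$. It has a residue $\res_x\chi\in\Q_\ell/\Z_\ell$ at each cusp $x$. It defines a cyclic covering $U_\chi$, and $\Delta^1_{U_\chi}$ is a subquotient of $\Delta_U^2$. We write $\alpha\chi=\chi\circ\alpha^{-1}$.

\begin{lemma}\label{cusps}
Let $U$ have $r\ge3$ cusps and let $\alpha:\Delta_U^2\isom\Delta_V^2$ be admissible. There are a unique bijection $x\mapsto\alpha x$ of cusps and a unique $c\in\Z_\ell^\times$ with $\res_{\alpha x}(\alpha\chi)=c\res_x\chi$. If units $f$ on $\overline U$ and $f_V$ on $\overline V$ have corresponding divisors, then $\alpha$ carries the Kummer class of $f$ to $c$ times that of $f_V$.
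\end{lemma}

\begin{proof}
The weight $2$ part of $H^1(\overline U,\Q_\ell)$ has dimension $r-1$, so $V$ has $r$ cusps. For $\chi\ne1$, the $\chi$-part of $H^1(U_\chi,\overline\Q_\ell)$ has a nonzero part of weight $2$ exactly when some residue of $\chi$ vanishes. So $\alpha$ preserves the union of the kernels of the $\res_x$. These are distinct divisible subgroups of corank one, and a divisible group is not a finite union of proper subgroups. Hence $\alpha$ matches the kernels, and $\res_{\alpha x}\circ\alpha=c_x\res_x$. The only relation among the residues is that their sum is zero, so the $c_x$ are equal. Finally, Kummer classes of units are fixed by a power of Frobenius, and by weights such classes are determined by their residues.
\end{proof}

When $m\ge3$, the lemma applies to all abelian coverings. By uniqueness the bijections are compatible with one another and with the Galois groups, and $c$ is always the same.

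\begin{definition}
Let $\cM=\F^\times/\mu_{\ell^\infty}$, written additively. It is a $\Z[1/\ell]$-module. For a character $\chi$ of $U$, let $Z$ be the compactification of $U_\chi$. Choose a model of this cyclic covering over a subfield $\F_{p^N}$ of $k_\infty$, with Frobenius endomorphism $\Phi$, and let $N_\ell$ be the $\ell$-part of $N$. Put
\[u_U(\chi)=N_\ell^{-1}\cdot\bigl[\text{product of the nonzero eigenvalues of $\Phi$ on }H^1(Z,\cO_Z)^\chi\bigr]\in\cM.\]
\end{definition}

This does not depend on the choices, since a change of model multiplies $\Phi$ by a covering transformation. The same definition applies to coverings of $U$.

\begin{lemma}\label{unit}
{\rm(i)} If $\alpha:\Delta_U^2\isom\Delta_V^2$ is admissible, then $u_V(\alpha\chi)=u_U(\chi)$.

{\rm(ii)} If the Frobenius eigenvalues on all the $H^1(U_\chi,\overline\Q_\ell)$ span a subspace of dimension at most $2$ in $\overline\Q^\times\otimes\Q$, then $u_U$ is killed by a positive integer.
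\end{lemma}

\begin{proof}
Let $\tau$ be a covering transformation of $Z$ and $j\ge1$. The characteristic polynomial of $\tau\Phi^j$ on $H^1(Z,\Q_\ell)$ is integral and reduces modulo $p$ to that on $H^1_{\rm dR}(Z)$. As $\Phi$ kills differentials, the latter is, up to a power of the variable, the one on $H^1(Z,\cO_Z)$ (cf. \cite{Ma}). Fix a place $\mathfrak p$ of $\overline\Q$ over $p$. By the Brauer--Nesbitt theorem, the nonzero eigenvalues of $\Phi$ on $H^1(Z,\cO_Z)^\chi$ are the reductions of its $\mathfrak p$-unit eigenvalues on $H^1(U_\chi,\overline\Q_\ell)^\chi$. This gives (i).

In (ii) the subspace contains $p$, so it contains at most one element with valuation $0$ at $\mathfrak p$ and a given nonzero weight. Hence there is one algebraic $\mathfrak p$-unit $\pi$ such that every $\mathfrak p$-unit eigenvalue is $\pi^{N_\ell}$ times a root of unity. These eigenvalues have bounded degree over $\Q(\mu_{\ell^\infty})$, since the $\chi$-parts have bounded dimension. So the prime-to-$\ell$ orders of the roots of unity are bounded. The reduction of $\pi$ also has finite order.
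\end{proof}

The next lemma is a weight argument in the style of \cite{Na}. Write $\Delta(j)$ for the lower central series of $\Delta$.

\begin{lemma}\label{rigid}
Let $m\ge3$ and $\Delta=\Delta_U^m$.

{\rm(i)} An $\F$-automorphism of $\tilde U^m$ commuting with $\Delta$ is trivial.

{\rm(ii)} Let $\beta$ be an admissible automorphism of $\Delta$. Assume that $\beta$ is trivial on $\Delta/\Delta(3)$, or that $U$ has at least three cusps and $\beta$ is trivial on $\Delta_U^1$. Then $\beta$ is inner.
\end{lemma}

\begin{proof}
The graded Lie algebra $\gr\Delta$ is the free solvable Lie algebra of length $m$ over $\Z_\ell$, and is torsion-free \cite{Sh}. Modulo $\ell$ it has trivial center, because its last derived ideal embeds in a free module over the enveloping algebra of the quotient, which is a domain. The same holds for the free Lie algebra when $m=\infty$. In particular $\Delta$ is center-free.

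(i) Choose a Galois covering $U'$ of genus at least $2$ with metabelian group. The automorphism descends to $U'$ and acts trivially on $\Delta^1_{U'}$, so it is trivial on $U'$. Thus it lies in the center of $\Delta$.

(ii) Suppose that $\beta$ is trivial modulo $\Delta(j+1)$. It defines $\partial\in\Hom(\gr_1,\gr_{j+1})$. By the above, $\Hom(\gr_1,\gr_{j+1})/\operatorname{ad}(\gr_j)$ is torsion-free, and the class of $\partial$ in it is fixed by a power of Frobenius. The weights of $\gr_1$ lie in $\{-1,-2\}$. For $j\ge2$ all weights of this quotient are negative, so the class vanishes. We can then modify $\beta$ by an element of $\Delta(j)$, increase $j$, and pass to the limit.

Let $j=1$ and let $\gamma$ generate an inertia group. Apply Lemma \ref{cusps} to the subgroup $\Delta'=\langle\gamma\rangle\Delta^{\ell^n}\Delta(2)$. It shows that $\beta(\gamma)$ is a conjugate of $\gamma$ modulo $[\Delta',\Delta']$. As $n$ is arbitrary, $\partial(\gamma)\in[\gamma,\gr_1]$. The elements $\gamma$ span the weight $-2$ part of $\gr_1$, so $\partial$ strictly lowers weights. Its class therefore vanishes in this case too.
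\end{proof}

\section{Theta Divisors on Curves with Few Cusps}

Let $X$ be a proper smooth curve of genus $g$ over $\F$, with a set $S$ of $r\ge1$ cusps. We call $(X,S)$ \emph{thin} if $2g-2>pr$. Coverings of thin curves are thin. A divisor is \emph{cuspidal} if it is supported on $S$. Let $J$ be the Jacobian and $\cP$ a Poincar\'e bundle on $J\times X$, rigidified at a cusp.

Let $X^{1/p}$ be the curve with structure sheaf $\cO_X^{1/p}$. For a real divisor $E$ put $\nu(E)=\lfloor pE\rfloor-\lfloor E\rfloor$. Let $\cO_X^{1/p}(E)$ and $\cO_X(E)$ be defined by the condition $\dv\varphi+E\ge0$. Their quotient, a subsheaf of $\F(X)^{1/p}/\F(X)$, depends only on $n=\nu(E)$. We call it $B(n)$. It is a vector bundle of rank $p-1$, defined for every divisor $n$, and
\[\chi(B(n))=\deg n,\qquad B(n+(p-1)n')=B(n)(n'),\qquad B(n)^\vee\otimes\Omega_X=B(-n).\]
The duality is given by the Cartier operator applied to $\varphi\,d\psi$. The bundle $B(0)$ is that of \cite{Ra}, and the others are those of \cite{T2}. If $\deg n=0$, the determinant of cohomology of $B(n)\otimes\cP$ gives a section of a line bundle on $J$ of numerical class $(p-1)\theta$, where $\theta$ is the principal polarization. Its zero scheme $\Theta_n$ is the locus where $B(n)\otimes L$ has cohomology, and $\Theta_{-n}=[-1]^*\Theta_n$.

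Raynaud and Tamagawa proved $\Theta_n\ne J$ for special $n$. It can fail in general \cite{Ya}.

\begin{proposition}[Existence of Theta Divisors]\label{theta}
Let $(X,S)$ be thin and $n$ cuspidal.

{\rm(i)} If $\deg n=0$, then $\Theta_n\ne J$.

{\rm(ii)} If $\deg n\ge j(p-1)$ with $0\le j\le2$, then $H^1(B(n)\otimes L)$ and $H^0(B(-n)\otimes L^{-1})$ vanish outside a closed subset of $J$ of codimension at least $j+1$.
\end{proposition}

\begin{proof}
(i) Suppose $h^0=h^1>0$ for generic $L$. Replacing $n$ by $n+x-y$, with $x,y\in X$ general, lowers both numbers by one. The remaining generic sections, of the bundle and of its Serre dual, lie in the original bundles. Repeat this until the generic corank is one. Represent the cohomology by a map of vector bundles on $J$. Its kernel and the kernel of its transpose are reflexive of rank one, hence are line bundles $\cN^{-1}$ and $\cN'^{-1}$. The adjugate matrix shows that $(p-1)\theta-\cN-\cN'$ is numerically effective. For the Abel--Jacobi curve $X\subset J$ we get
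\begin{equation}\label{sum}\cN\cdot X+\cN'\cdot X\le(p-1)g.\end{equation}

Return to the original $n$, and write $n=v-\lfloor v/p\rfloor$ with $v$ cuspidal. Coefficientwise,
\begin{equation}\label{vn}pn/(p-1)-S\le v\le pn/(p-1).\end{equation}
The exterior derivative embeds $B(n)$ in the line bundle $\Omega_{X^{1/p}}(v+S)$, of degree $d\le2g-2+r$. The kernel thus gives an effective divisor on $J\times X^{1/p}$ of class $\cN+\cP+d\cdot\mathrm{pt}$, where $\cP$ also denotes its pull-back.

Put $\lambda=2/(p-1)$. For a suitable sign, the map $(L,x)\mapsto(p-1)L\pm2x$ from $J\times X^{1/p}$ to $J$ pulls $\theta$ back to a positive multiple of $\lambda^{-1}\theta+\cP+\lambda pg\cdot\mathrm{pt}$. Let $\Gamma$ be a general fiber. It has degree zero on this class and nonnegative degree on effective divisors. A class $\cN$ from $J$ has degree $\lambda^2p(\cN\cdot X)(\mathrm{pt}\cdot\Gamma)$ on $\Gamma$. Subtracting the two classes, we obtain
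\[d\ge2\lambda pg-\lambda^2p\,(\cN\cdot X).\]
The same argument applies to $B(-n)$ and $\cN'$. Adding and using \eqref{sum} gives $2g-2+r\ge2pg/(p-1)$, which contradicts thinness.

(ii) The two groups are dual, and the case $j=0$ follows from (i). Let $j\ge1$, and let $T$ be a component of codimension at most $j$ of the locus $H^1\ne0$. Fix a cusp $x_0$. For all $x\in X$, the translate $T+x_0-x$ lies in the corresponding locus for $n-(p-1)x_0$, which has codimension at least $j$ by induction. So these translates all equal $T$. Then $T=J$, contrary to the case $j=0$.
\end{proof}

\begin{lemma}\label{isob}
Let $(X,S)$ be thin and $n,n'$ cuspidal. If $B(n)\simeq B(n')$, then $n-n'$ is $p-1$ times a principal divisor.
\end{lemma}

\begin{proof}
Choose $v,v'$ as in \eqref{vn}. The degrees of $n,n'$ agree, so $\deg(v'-v)\le r$. The isomorphism gives an $\cO_X$-linear map $\cO_{X^{1/p}}(v)\to\Omega_{X^{1/p}}(v'+S)$. This is a differential operator of some order $j<p$. Its symbol is a nonzero section of a line bundle of degree at most $2r-(j-1)(2g-2)$, so $j\le1$. The operator kills $1$, hence is $\varphi\mapsto h\,d\varphi$. All its values are exact, which forces $h\in\F(X)$. So the isomorphism is multiplication by $h$.
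\end{proof}

\begin{definition}
Let $(X,S)$ be thin, $n$ cuspidal of degree $2p-1$, and $Z\subset S$ with $\sharp Z\ge2p$. For the generic point $L$ of $J$, let $\Ev(n,Z)\subset\F(J)^Z$ be the image of $H^0(B(n)\otimes L)$ in $\bigoplus_{z\in Z}(B(n)/B(n-z))\otimes L$. It is defined up to rescaling the coordinates.
\end{definition}

By Proposition \ref{theta}, this space has dimension $2p-1$, and any $2p-1$ coordinates on it are independent. So any $2p$ coordinates satisfy a linear relation, unique up to a scalar, with no zero coefficient. These relations determine the space.

\begin{proposition}[Reconstruction of the Curve]\label{FM}
Let $(X,S,n,Z)$ and $(X',S',n',Z')$ be as above, with $Z$ and $Z'$ identified and of cardinality $6p$. Let $\pi:A\to J$ and $\pi':A\to J'$ be surjective homomorphisms of abelian varieties.

{\rm(i)} No rescaling of $\Ev(n,Z)$ over $\F(A)$ is defined over $\F$.

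{\rm(ii)} If $\Ev(n,Z)$ and $\Ev(n',Z')$ agree over $\F(A)$ up to rescaling, there is an isomorphism $\phi:X\isom X'$ with $\pi=\phi^*\circ\pi'$ and $\phi^*B(n')\simeq B(n)$.
\end{proposition}

\begin{proof}
We begin with (ii). The rescaling factors solve linear equations, so we may replace $A$ by its image in $J\times J'$. Let $\cW$ be the pull-back to $A$ of the direct image of $B(n)\otimes\cP$, and $\cP_z$ that of $\cP|_{J\times z}$. By Proposition \ref{theta}(ii):
\begin{itemize}
\item[(a)] outside codimension $3$, $\cW$ is locally free and surjects onto each $\cP_z$;
\item[(b)] outside codimension $2$, $\cW$ is a subbundle of the sum of any $3p$ of the $\cP_z$.
\end{itemize}
The same holds for $\cW'$. The rescaling consists of rational maps $h_z:\cP_z\dashrightarrow\cP'_z$. At a prime divisor with local equation $\varpi$, choose an integer $j$ such that at least $3p$ of the $h_z$ have order $\ge j$ and at least $3p$ have order $\le j$. By (b), the rescaling identifies $\cW$ with $\varpi^j\cW'$ there. By (a), every $h_z$ then has order $j$. So there is a line bundle $\cN$ with $\cP_z\simeq\cP'_z\otimes\cN$ for all $z$, and $\cW\simeq\cW'\otimes\cN$ in codimension one. In particular $\cN\in\operatorname{Pic}^0(A)$.

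The direct image complex of $B(-n)\otimes\cP^{-1}$, pulled back to $A$, is a single sheaf with a locally free resolution of length one. Outside codimension $3$ it is the vector bundle $\cW^\vee$, so it is reflexive. It is also the Fourier--Mukai transform of $\iota_*B(-n)$, where $\iota:X\to A^\vee$ sends $x$ to $\cP_x^{-1}$. The Fourier--Mukai functor is an equivalence exchanging translations with twists by $\operatorname{Pic}^0$ \cite{Mu}. Hence, after translating $\iota'$,
\[\iota_*B(-n)\simeq\iota'_*B(-n').\]
Let $C$ be the normalization of the common support. As $\pi^\vee$ has finite kernel, $C$ has genus at least $g\ge2$. So $X\to C$ is purely inseparable, and likewise $X'\to C$. Comparing ranks shows that the degrees agree. This gives $\phi$ with $\iota=\iota'\phi$, that is, $\pi=\phi^*\circ\pi'$. Since $A\subset J\times J'$, it follows that $\pi$ is an isomorphism. Thus $\iota$ is an embedding, and $\phi^*B(-n')\simeq B(-n)$.

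For (i) we may take $A=J$. A rescaling defined over $\F$ gives a trivial subbundle of $\cO_J^Z$ satisfying (a) and (b). The first paragraph then shows that all $\cP_z$ are isomorphic, which is false.
\end{proof}

The next lemma extracts the relations defining $\Ev$ from theta divisors on a covering.

\begin{lemma}\label{move}
Let $(X',S')$ be thin. Let $\rho:X''\to X'$ be the covering $w^D=f$, where $D>2$ is a power of $\ell$ and $\dv f=M_0(S_+-S_-)$, with $\ell\nmid M_0$ and disjoint sets of cusps $S_\pm$. Let $R$ be a sum of $2p-1$ distinct points of $X''$ over $S_+$ and one point over $S_-$. There is a cuspidal divisor $n_*$ of degree $2p-1$ on $X'$ such that the following hold for each cuspidal divisor $n$ of degree zero disjoint from $S_\pm$.

{\rm(i)} $\Theta_{\rho^*n}$ does not contain $\rho^*J'$.

{\rm(ii)} The coordinates of $\Ev(n+n_*,S'-S_+-S_-)$ can be scaled so that the following holds. Let $z_1,\dots,z_{2p}$ be distinct cusps outside $S_\pm$, with lifts $\tilde z_h$, and let $(c_h)$ be the relation among their coordinates. Let $C=\sum\tau_h\tilde z_h$ with $\tau_h\in\Gal(X''/X')$. Then the section defining $\Theta_{\rho^*n+R-C}$ pulls back on $J'$ to a nonzero constant times
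\[s\cdot\sum_hc_h\xi_h,\qquad\xi_h=(\tau_hw/w)^{2/(pM_0)},\]
where $s$ is a nonzero rational section independent of the $\tau_h$.
\end{lemma}

\begin{proof}
Put $E=M_0(S_+-S_-)/D$. Decomposing under the Galois group gives
\[\rho_*B(\rho^*n)=\bigoplus_{0\le j<D}w^jB(n+\nu(jE)).\]
Each $\nu(jE)$ has degree zero, because $\sharp S_+=\sharp S_-$ and $\nu(-t)=-\nu(t)$ for $t\in\Z[1/\ell]$. So (i) follows from Proposition \ref{theta}.

Adding a point over $S_\pm$ allows a pole of order $1/p$ there. This enlarges only the summand $j=j_\pm$, where $pM_0j_\pm\equiv\mp1\pmod D$. For generic $L$ on $X'$, the space $H^0(B(\rho^*n+R)\otimes\rho^*L)$ is therefore the sum of $w^{j_+}H^0(B(n+n_*)\otimes L)$ and a line spanned by some $w^{j_-}\omega$. Here $n_*$ is $\nu(j_+E)$ plus the $2p-1$ chosen points of $S_+$.

The section in question is the one for $\rho^*n$, multiplied by the determinant of the evaluation of this space at $C$. No $\omega(z)$ vanishes, by Proposition \ref{theta}, and we scale the coordinates so that $\omega(z)$ becomes $w(\tilde z)^{j_+-j_-}$. Expanding the determinant along the row of $\omega$ gives the formula, since $j_--j_+\equiv2/(pM_0)\pmod D$.
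\end{proof}

In (ii) one lift $\tilde z$ of each cusp is fixed once and for all.

\section{Hasse--Witt Determinants and Anabelian Geometry}

We keep the notation of \S1. The following is Boxall's theorem \cite{Bo}. We recall its proof, since we need it for semi-abelian varieties.

\begin{lemma}\label{boxall}
An irreducible closed subvariety $T$ of a semi-abelian variety $A$ over $\F$ in which the $\ell$-power torsion points are dense is a translate of a semi-abelian subvariety. In particular, a rational function on an abelian variety that takes values in $\mu_{\ell^\infty}$ at a dense set of $\ell$-power torsion points is constant.
\end{lemma}

\begin{proof}
Divide by the stabilizer of $T$, and take a finite field over which $T$ and the points of $A[\ell^2]$ are defined. A non-rational $\ell$-power torsion point $P$ has a conjugate $P+e$ with $0\ne e\in A[\ell]$. If $\dim T>0$, it follows that $T=T+e$ for some such $e$, a contradiction. For the last assertion, apply this to the graph in $A\times\mathbb G_m$.
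\end{proof}

Write $I=\Gal(k_\infty/\F_p)$ additively, with Frobenius element $1$. The cyclotomic character $i\mapsto p^i$, from $I$ to $\Z_\ell^\times$, has finite kernel and open image. A superscript $(i)$ denotes conjugation by $x\mapsto x^{p^{-i}}$. We integrate locally constant $\cM$-valued functions on $I$ and on $\Z_\ell^\times$ by giving the Sylow pro-$\ell$ subgroups mass one.

Let $(X,S)$ be a thin covering of $U$, and put $W=X-S$. Choose distinct cusps $x_1,y_1,\dots,x_s,y_s$, and for $t\in\mathbb R^s$ write $t\delta=\sum t_k(x_k-y_k)$. Divide the indices into three blocks. Let $\Lambda\subset\Z^s$ be a direct sum of subgroups supported on the blocks, such that $\lambda\delta$ is principal for all $\lambda\in\Lambda$. For $L\in J[\ell^\infty]$ and $t\in\Lambda[1/\ell]/\Lambda$, an $\ell$-power multiple of the $\Q$-divisor class $L+t\delta$ is principal. Kummer theory attaches to it a character $\chi_{L,t}$ of $W$.

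\begin{lemma}\label{HW}
There are nonzero functions $\vartheta_v\in k_\infty(J)$, for $v\in\Z^s/p\Lambda$, with the following properties.

{\rm(i)} $\dv\vartheta_v-p\,\Theta_{(v-\lfloor v/p\rfloor)\delta}$ is a sum of three divisors, each depending on only one block of $v$.

{\rm(ii)} For all $L\in J[\ell^\infty]$ outside a finite union of proper algebraic subgroups, and all $t$,
\[p\cdot u_W(\chi_{L,t})=\int_I\vartheta_{\lfloor p\cdot p^it\rfloor}(p^iL)^{(i)}\,di.\]
In any set of coordinates, $\lfloor\,\cdot\,\rfloor$ may be replaced by $\lceil\,\cdot\,\rceil-1$.
\end{lemma}

\begin{proof}
Put $y=\sum y_k$. For $v\in\Z^s$ let $\mathcal H_v$ be the vector bundle on $J$ with fibers $H^1(L(v\delta-y))$. Choose functions $f_\lambda$ with divisor $\lambda\delta$, multiplicatively in $\lambda\in\Lambda$, and use them to identify $\mathcal H_{v+\lambda}$ with $\mathcal H_v$. The class of $\det\mathcal H_v$ in $\operatorname{Pic}J$ is an affine function of $v$. So we can choose rational trivializations of these line bundles, periodic under $\Lambda$, whose divisors are sums of three terms depending on one block each.

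The $p$-th power map gives a linear map $\operatorname{Frob}_J^*\mathcal H_{\lfloor v/p\rfloor}\to[p]^*\mathcal H_v$. Let $\vartheta_v$ be its determinant. This map is the Frobenius pull-back of the map on $H^1$ induced by
\[\cO_X(\lfloor v/p\rfloor\delta-y)\subset\cO_{X^{1/p}}(v\delta-y),\]
whose cokernel is $B((v-\lfloor v/p\rfloor)\delta)$. Now Proposition \ref{theta} gives $\vartheta_v\ne0$ and (i).

Only finitely many $v$ occur in (ii). By Lemma \ref{boxall}, the $\ell$-power torsion points on the corresponding theta divisors, and on the divisors of the trivializations, lie in finitely many proper algebraic subgroups. These subgroups are stable under $\Z_\ell^\times$, and we take $L$ outside them.

Let $Z\to X$ be the covering defined by $\chi=\chi_{L,t}$, and $\tilde y$ the reduced preimage of $y$. The $\chi^{p^i}$-part of $H^1(Z,\cO(-\tilde y))$ is the fiber of $\mathcal H_{\lfloor p^it\rfloor}$ at $p^iL$. The $f_\lambda$ and the rigidification of $\cP$ give a model of $Z$ over a subfield $\F_{p^N}$ of $k_\infty$, compatible with these identifications. Its Frobenius is the composite of $N$ $p$-th power maps. So its determinant on the $\chi$-part is
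\[\prod_{0\le i<N}\vartheta_{\lfloor p^{i+1}t\rfloor}(p^iL)^{p^{N-1-i}}\ne0.\]
Passing to $H^1(Z,\cO)$ removes only eigenvalues in $\mu_{\ell^\infty}$, which come from the permutation of $\tilde y$. This proves the formula. Using $x_k$ in place of $y_k$ in the definition of $\tilde y$ replaces $\lfloor t_k\rfloor$ by $\lceil t_k\rceil-1$.
\end{proof}

For a function $h$ on $(\Z/K)^2$, put
\[\nabla h(a,b)=h(a,b)-h(a-1,b)-h(a,b-1)+h(a-1,b-1).\]
We identify $h$ with the step function $t\mapsto h(\lfloor Kt\rfloor)$ on $(\mathbb R/\Z)^2$.

\begin{proposition}\label{key}
Let $U$ have at least three cusps.

{\rm(i)} If $\alpha:\Delta_U^3\isom\Delta_V^3$ is admissible, then for every $j$ some isomorphism of schemes $\overline U\isom\overline V$ induces $\alpha$ on $\Delta^1/\ell^j$.

{\rm(ii)} There is an abelian covering $W$ of $U$ such that no positive integer kills $u_W$.
\end{proposition}

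\begin{proof}
We prove (i), and deduce (ii) from the argument at the end. Let $X,Y$ be the compactifications of $\overline U,\overline V$. Each covering of $X$ and each cuspidal divisor below has a counterpart for $Y$, through $\alpha$ and Lemma \ref{cusps}. Let $c$ be the constant of that lemma.

\smallskip\noindent\emph{Step 1: the coverings.}
Choose cusps $x,y,z$ of $X$, and a unit $f$ whose divisor is a positive multiple of $x-y$ that is principal on $Y$ too. Let $X_e$ be the compositum of the covering defined by $\Delta_U^1/\ell^j$ and the covering defined by $f^{1/\ell^e}$. Enlarging $j$, we may assume that every $X_e$ is thin and has more than $12p$ cusps over each of $x,y,z$. For $e$ at least some $e_0$, the divisor of $f^{1/\ell^e}$ is $M_0(S_+-S_-)$, where $M_0$ is prime to $\ell$ and $S_+,S_-$ are the fibers over $x,y$. Put
\[X_\flat=X_{e_0},\qquad X'=X_e,\qquad X''=X_{e+d},\]
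with $d$ and then $e\ge e_0$ to be chosen below. The covering $X''\to X_\flat$ is totally ramified over $x,y$ and unramified elsewhere. In particular pull-back of divisor classes along it is injective. By Lemma \ref{cusps}, the coverings of $Y$ have the same description.

\smallskip\noindent\emph{Step 2: a formal step function.}
Let $G=\Gal(X_\flat/X)$. Choose four $G$-conjugates $\delta_1,\dots,\delta_4$, with disjoint supports, of a difference of two cusps of $X_\flat$ over $z$. Choose $M$ prime to $\ell$ and a power $Q$ of $\ell$ such that $QM\delta_1$ is principal on $X_\flat$ and on $Y_\flat$. Put
\[\epsilon_1=M((1+\ell)\delta_1-\delta_2),\qquad\epsilon_2=M((1+\ell)\delta_3-\delta_4),\qquad K=pM(1+\ell).\]
Let $P_X$ be the group of cuspidal divisors on $X_\flat$ modulo $p-1$ times the principal ones. Off the grid lines, the formula
\[h_X(t_1,t_2)=\sum_{0\le j_1,j_2<Q}\bigl[\nu\bigl((t_1+j_1)\epsilon_1+(t_2+j_2)\epsilon_2\bigr)\bigr]\]
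defines a function from $(\Z/K)^2$ to the group ring $\Z[P_X]$. Define $h_Y$ similarly.

We claim that $\nabla h_X(1,1)\ne0$. This element is the sum of the translates of $[\delta_1+\delta_3]+[0]-[\delta_1]-[\delta_3]$ by the $(p-1)(j_1\epsilon_1+j_2\epsilon_2)$. If it vanished, the divisor class of $\delta_1$ or $\delta_3$ would lie in the group generated by those of $\epsilon_1,\epsilon_2$. That is an $\ell$-group contained in $\mathfrak m\delta_1$, where $\mathfrak m\subset\Z[G]$ is generated by $\ell$ and the augmentation ideal. By Nakayama's lemma $\delta_1$ would be principal. This is impossible in positive genus.

Let $\zeta=e^{2\pi i/K}$ and
\[\widehat h_X(a,b)=\sum_{k\bmod K}\nabla h_X(a,k)\zeta^{bk}.\]
Take the least $b\ge1$ such that $\widehat h_X(a,b)$ or $\widehat h_Y(a,b)$ is nonzero for some $a$. By symmetry we may assume $\widehat h_X(a,b)\ne0$. As $\ell\nmid K$, we may take for $a$ a positive integer in the image of $I\to\Z_\ell^\times$. Choose a linear map $\Upsilon:\Z[\zeta]\to\Z$ with $\Upsilon\widehat h_X(a,b)\ne0$.

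The \emph{position} of the conjugate $X^{(i)}$ is $p^i$, and that of $Y^{(i)}$ is $cp^i$. A \emph{term} $\sigma$ consists of a conjugate of $X$ or $Y$ at position $\pm a$, together with a class $[n_\sigma]$ occurring in $a\Upsilon\widehat h_X(\pm a,\pm b)$ or in $-a\Upsilon\widehat h_Y(\pm a,\pm b)$, respectively. Let $e_\sigma\ne0$ be the coefficient of that class, and choose $n_\sigma$ supported on the $\delta_k$. Call $\sigma$ positive or negative according to the sign of its position. The set of terms is finite and independent of $d$ and $e$. It contains a positive $X$-term. We now fix $d$ so that $D=\ell^d>4\sum|e_\sigma|$.

\smallskip\noindent\emph{Step 3: a relation among theta divisors.}
On $X''$ choose $R$ and $C=\sum\tau_h\tilde z_h$ as in Lemma \ref{move}, with the $z_h$ over $z$ and away from the $\delta_k$. We apply Lemma \ref{HW} to $X''$ and $Y''$. The three blocks are obtained by pairing off the points of the pull-backs of $\delta_1,-\delta_2$, those of $\delta_3,-\delta_4$, and those of $R-C$. We identify $t$ with $t\delta$. Let $\Lambda$ be generated by $Q\epsilon_1$, $Q\epsilon_2$ and a multiple $M_1(R-C)$ that is principal on both curves. By Lemma \ref{cusps}, $\alpha\chi_{L,t}=\chi_{\alpha L,ct}$.

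Fix $t_3\in M_1\Z[1/\ell]$ slightly larger than $1/(pa)$. For $L$ such that $L$ and $\alpha L$ avoid the excluded subgroups, and for $\gamma\in\Z_\ell^\times$, put
\[H(\gamma;t_1,t_2)=\sum_{0\le j_1,j_2<Q}\Bigl(\sum_{p^i=\gamma}\vartheta^X_v(p^iL)^{(i)}-\sum_{cp^i=\gamma}\vartheta^Y_v(p^i\alpha L)^{(i)}\Bigr)\in\cM,\]
where
\[v=\bigl\lfloor p\bigl((t_1+j_1)\epsilon_1+(t_2+j_2)\epsilon_2+\gamma t_3(R-C)\bigr)\bigr\rfloor\]
and $\gamma t_3$ is taken modulo $M_1$. For $t\in(\Z[1/\ell]/\Z)^2$, Lemma \ref{HW}(ii) expresses $\int H(\gamma;\gamma t)\,d\gamma$ as a multiple of a sum of differences $u(\chi)-u(\alpha\chi)$. So this integral vanishes by Lemma \ref{unit}(i), with either convention on the grid lines. Proposition \ref{orbit}, with $N=ab$, gives an integer $B>0$, independent of $L$, such that
\begin{equation}\label{local}B\sum_{a'b'=ab,\ \ell\nmid a'}|a'|\sum_{k\bmod K}\Upsilon(\zeta^{b'k})\,\nabla H(a';a',k)=0.\end{equation}

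Let $A''$ be the Zariski closure of the image of $J_{X''}[\ell^\infty]$ under the maps $L\mapsto p^iL^{(i)}$ and $L\mapsto p^i(\alpha L)^{(i)}$, for $i=0$ and the finitely many $i$ occurring in \eqref{local}. It is an abelian subvariety of a product of Jacobians, and surjects onto each factor. The left side of \eqref{local} is the class of the value of one rational function on $A''$, and the permitted $L$ are dense in $A''$. By Lemma \ref{boxall} this function is constant.

We compute its divisor by Lemma \ref{HW}(i). The operator $\nabla$ kills the divisors that depend on one block. The summands with $|a'|>a$ vanish by the minimality of $b$, since $\Theta_n$ is unchanged when $p-1$ times a principal divisor is added to $n$. Moreover $\nu(a't_3)$ is $0$ for $|a'|<a$, and $\pm1$ for $a'=\pm a$. Writing $\pi_\sigma$ for the projections, we obtain
\begin{equation}\label{rel}\sum_\sigma e_\sigma\,\pi_\sigma^*\Theta_{n_\sigma\pm(R-C)}=\mathfrak D\qquad\text{on }A''.\end{equation}
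Here $\mathfrak D$ is independent of $C$. It is an integral combination of pull-backs of divisors $\Theta_n$, with $n$ coming from $X_\flat$ or $Y_\flat$ and supported over $z$.

\smallskip\noindent\emph{Step 4: separating the terms.}
Define $A'$ from $X',Y'$ as $A''$ was defined from $X'',Y''$. Read \eqref{rel} as a proportionality between two products of sections, and pull it back along $A'\to A''$.

Let $\psi(\tau)=\tau w/w$ be the Kummer character of $X''\to X'$. On a curve at position $\gamma$, the corresponding character is $\psi^{1/\gamma}$. Put $\xi_h=\psi(\tau_h)^{2/(apM_0)}$. By Lemma \ref{move}, each positive term contributes a linear form $P_\sigma$ in $\xi_1,\dots,\xi_{2p}$. Since $\Theta_{-n}=[-1]^*\Theta_n$, each negative term contributes a linear form $P_\sigma$ in $\xi_1^{-1},\dots,\xi_{2p}^{-1}$. All coefficients are nonzero elements of $\F(A')$, and
\[\prod_{e_\sigma>0}P_\sigma(\xi)^{e_\sigma}=\kappa(\xi)\,F\prod_{e_\sigma<0}P_\sigma(\xi)^{-e_\sigma},\]
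with $\kappa(\xi)\in\F^\times$ and with $F\in\F(A')^\times$ independent of $\xi$.

Pull this back by the two projections $\mathrm{pr}_1,\mathrm{pr}_2$ of $A'\times A'$, and cross-multiply to eliminate $\kappa$. Each $\xi_h$ takes at least $D/2>2\sum|e_\sigma|$ values. So the result is an identity of Laurent polynomials, and
\[\prod_\sigma(\mathrm{pr}_1^*P_\sigma/\mathrm{pr}_2^*P_\sigma)^{e_\sigma}\in\F(A'\times A')^\times\]
for indeterminate $\xi$. All the forms are irreducible. As $2p\ge3$, a positive form is not associate to a negative one. A form $\mathrm{pr}_1^*P_\sigma$ can be associate to a form $\mathrm{pr}_2^*P_{\sigma'}$ only if $P_\sigma$ is \emph{constant}, by which we mean proportional to a form over $\F$. By unique factorization, for each positive $\sigma$ with nonconstant $P_\sigma$,
\begin{equation}\label{cancel}\sum_{\sigma'\text{ positive},\ P_{\sigma'}\propto P_\sigma}e_{\sigma'}=0.\end{equation}

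The number of cusps of $X'$ available as $z_h$ tends to infinity with $e$. Color each set of $2p$ of them by recording which $P_\sigma$ are constant and which pairs are proportional. The number of colors is independent of $e$. By Ramsey's theorem, for large $e$ there is a set $Z$ of $6p$ such cusps all of whose subsets of size $2p$ have the same color. For positive $\sigma$, the forms $P_\sigma$ are the relations defining $\Ev(n_\sigma+n_*,Z)$. So none is constant, by Proposition \ref{FM}(i). If $P_{\sigma'}\propto P_\sigma$, then Proposition \ref{FM}(ii) gives an isomorphism $\phi$ between the corresponding conjugates of $X'$ or $Y'$, with
\begin{equation}\label{phi}\pi_\sigma=\phi^*\circ\pi_{\sigma'},\qquad\phi^*B(n_{\sigma'}+n_*)\simeq B(n_\sigma+n_*).\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.}
A lift of $i$ to $\Gal(\F/\F_p)$ identifies the schemes $X'$ and $X'^{(i)}$. Under this identification, $L$ and $p^iL^{(i)}$ define the same character of the fundamental group. Fix a positive $X$-term $\sigma$.

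Suppose that an $X$-term $\sigma'$ occurs in \eqref{cancel}. By \eqref{phi}, $\phi$ becomes an automorphism of the scheme $X'$ that acts trivially on $H^1(X',\Z_\ell)$. Since $X'$ has genus at least $2$, the profinite group of all such automorphisms commutes with $\Gal(X'/X)$. It also embeds in $\Gal(\F/\F_p(\mu_{\ell^\infty}))$, whose order is prime to $\ell$. Distinct cusps of $X$ have distinct nontrivial inertia groups in $\Gal(X'/X)$. So this group preserves the fiber over each cusp, and acts on it through a quotient of the $\ell$-group $\Gal(X'/X)$. Hence $\phi$ fixes every cusp. Now \eqref{phi} and Lemma \ref{isob} give $[n_{\sigma'}]=[n_\sigma]$ in $P_X$, and so $e_{\sigma'}=e_\sigma$.

The $X$-terms in \eqref{cancel} therefore have nonzero sum, and some $Y$-term occurs. Its $\phi$ is an isomorphism of schemes $X'\isom Y'$ inducing $\alpha$ on $H^1(\,\cdot\,,\Z_\ell)$. As $\F$-automorphisms act faithfully on $H^1$, it is equivariant for $\alpha:\Gal(X'/X)\isom\Gal(Y'/Y)$. So it descends to $X\isom Y$ and preserves the branch loci, which are the sets of cusps. This proves (i).

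If (ii) were false, we could run the argument with everything referring to $Y$ omitted, multiplying $H$ by an integer that kills $u$ on $X''$. Step 5 would then contradict \eqref{cancel}.
\end{proof}

\begin{theorem}\label{thm}
Theorem \ref{A} holds.
\end{theorem}

\begin{proof}
By weights, $\Delta_U^m$ is the kernel of the map from $\Pi_U^m$ to its maximal torsion-free abelian quotient. So $\alpha$ preserves $\Delta^m$, and sends the Frobenius element to a power of the Frobenius element. Let $\mu\in\Z_\ell^\times$ be the $\ell$-component of the exponent. Put $U_1=U$ if $U$ has at least three cusps. Otherwise let $U_1$ be the covering defined by $\Delta_U^1/\ell$, which has at least three cusps.

We first show that $\alpha$ is admissible. Consider the coverings $Z$ of $U$ for which $\Delta_Z^1$ is a subquotient of $\Delta_U^m$. The $\ell$-adic logarithms of their Frobenius eigenvalues are $\mu$ times those of the corresponding coverings of $V$. By Proposition \ref{key}(ii) for $U_1$ and Lemma \ref{unit}(ii), three of these logarithms are linearly independent over $\Q$. The $\ell$-adic six exponentials theorem \cite{Se} says that if $x_1,x_2$ and $y_1,y_2,y_3$ are two $\Q$-independent families and the $\exp(x_iy_j)$ converge, then one of these six numbers is transcendental. It forces $\mu\in\Q$. The eigenvalues are Weil numbers, so the characteristics agree and $\mu>0$. Taking a covering on which both weights occur, we find that the cardinalities of the base fields satisfy $q_U=q_V^\mu$. Suitable powers of both Frobenius elements act through pro-$\ell$ groups. So $\alpha|_{\Delta_U^m}$ is admissible over a common finite extension.

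Suppose that $U$ has at least three cusps. The set of isomorphisms $\overline U\isom\overline V$ is profinite. By Proposition \ref{key}(i) and compactness, one of them induces $\alpha$ on $\Delta^1$. By Lemma \ref{rigid}(ii), a suitable lift of it induces $\alpha$ on $\Delta^m$.

In the remaining case, what we have just proved gives an isomorphism $\tilde U_1^3\isom\tilde V_1^3$ inducing $\alpha$ on $\Delta^3_{U_1}$. By Lemma \ref{rigid}(i) it is equivariant for all of $\Gal(\tilde U_1^3/\overline U)$. So it descends to an isomorphism $\overline U\isom\overline V$ inducing $\alpha$ modulo $\Delta(3)$, and Lemma \ref{rigid}(ii) applies again. Uniqueness follows from Lemma \ref{rigid}(i). This proves (i).

For (ii), let $\phi:\tilde U^m\isom\tilde V^m$ be the isomorphism found, and let $\gamma\in\Pi_U^m$. Now $q_U=q_V$, so $\phi\gamma\phi^{-1}$ and $\alpha(\gamma)$ act in the same way on $\F$. They also act in the same way on $\Delta_V^m$. By Lemma \ref{rigid}(i) they are equal.
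\end{proof}

\begin{corollary}\label{cor}
Let $U,V$ be hyperbolic curves over finite fields, possibly proper. Let $\Sigma$ be a set of primes containing a prime $\ell$ different from both characteristics. Every Frobenius-preserving isomorphism $\alpha$ between their geometrically pro-$\Sigma$ tame fundamental groups is induced by an isomorphism $\tilde U\isom\tilde V$ over an isomorphism $U\isom V$.
\end{corollary}

For cofinite $\Sigma$ every isomorphism is Frobenius-preserving \cite[Proposition 1.15]{ST1}.

\begin{proof}
The curves have the same type, by the proposition just cited. We claim that some isomorphism $\overline U\isom\overline V$ induces $\alpha$ on $\Delta^1$. For affine curves this follows from Theorem \ref{A}. For proper curves, $\alpha$ matches the decomposition groups of closed points in $\Pi^\infty$ \cite[Corollary 1.25]{ST1}. After a constant extension it matches those of two rational points $x,y$. Mochizuki's cuspidalization theorem (\cite{Mo}; see \cite[Theorem 2.7]{ST1}) then lifts it to $\Pi^\infty_{U-x}\isom\Pi^\infty_{V-y}$, and Theorem \ref{A} applies.

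Apply the claim to the Galois coverings of genus at least $2$ given by open normal subgroups. For each we get a nonempty compact set of isomorphisms. They are equivariant, because $\F$-automorphisms act faithfully on $\Delta^1$. So these sets form an inverse system, and any element of its limit induces $\alpha$.
\end{proof}

\begin{proposition}\label{counter}
Theorem \ref{B} holds.
\end{proposition}

\begin{proof}
By specialization, $\Delta=\Delta_U^2$ is also the corresponding group for $\mathbb P^1_{\overline\Q}-\{0,1,\infty\}$. Let $\mathcal G$ be the image of $G_\Q$ in $\operatorname{Out}\Delta$. It contains the Frobenius $\varphi$ of $U$. It acts on $\Delta^1$ by the cyclotomic character $\mathcal G\to\Z_\ell^\times$, which is surjective and has pro-$\ell$ kernel $\mathcal G_1$.

We use Ihara's power series \cite{Ih}. The group $[\Delta,\Delta]$ is free of rank one over $\Z_\ell[[\Delta^1]]$. An element $\sigma\in\mathcal G_1$ acts on it by a unit $F_\sigma$, defined modulo $\Delta^1$. If $\sigma$ multiplies the generators $x,y$ by $[x,y]^a,[x,y]^b$, then, up to unit factors in $a$ and $b$, we have $F_\sigma=1+a(y-1)-b(x-1)$. As $x-1$ and $y-1$ are coprime, $F_\sigma=1$ forces $\sigma$ to be inner. So $\sigma\mapsto F_\sigma$ is an injective homomorphism.

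Let a star denote the involution given by inversion on $\Delta^1$. For $\chi$ nontrivial on all three inertia groups, $F_\sigma(\chi)$ is the eigenvalue of $\sigma$ on the $\chi$-part of the homology of a Fermat curve. The Weil pairing gives $F_\sigma(\chi)F_\sigma(\chi^{-1})=1$ for all such $\chi$. Hence $F_\sigma^*=F_\sigma^{-1}$.

The prime-to-$\ell$ part $\iota$ of $\varphi$ is an involution with cyclotomic character $-1$. Conjugation by $\iota$ sends $F_\sigma$ to $F_\sigma^*$, so it inverts $\mathcal G_1$. As $\ell$ is odd, the Frattini argument shows that the centralizer of $\iota$ maps isomorphically onto $\Z_\ell^\times$. This centralizer is abelian and contains $\varphi$. Since $\Delta$ is center-free, each of its elements extends to a Frobenius-preserving automorphism of $\Pi_U^2$.

An automorphism of the scheme $\overline U$ acting on $\Delta^1$ by a scalar fixes the three cusps, so it is a Galois conjugation. The scalar then lies in the closure of $p^\Z$, which is contained in $\pm(1+\ell\Z_\ell)\ne\Z_\ell^\times$.
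\end{proof}

\section{Recovering Local Relations from Orbit Sums}

It remains to prove the following statement, which is independent of the preceding sections. Let $K$ be prime to $\ell$ and $\zeta=e^{2\pi i/K}$. Put $T=(\Z[1/\ell]/\Z)^2$, on which $\Z_\ell^\times$ acts.

\begin{proposition}[Localization of Orbit Sums]\label{orbit}
There is an integer $B>0$, depending only on $K$ and $\ell$, with the following property. Let $H:\Z_\ell^\times\times(\Z/K)^2\to\cM$ be locally constant. Suppose that
\[\int_{\Z_\ell^\times}H(\gamma;\gamma t)\,d\gamma=0\qquad\text{for all }t\in T,\]
for each of the four choices of one-sided values on the grid lines. Then for every $N\ge1$,
\[B\sum_{\substack{a,b\in\Z\\ab=N,\ \ell\nmid a}}|a|\sum_{k\bmod K}\nabla H(a;a,k)\otimes\zeta^{bk}=0\qquad\text{in }\cM\otimes\Z[\zeta].\]
\end{proposition}

We first recall the facts that we use. Put $q=e^{2\pi i\tau}$. For $0\ne v\in\Q^2/\Z^2$, represented with $0\le v_1<1$, the Siegel unit is
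\[g_v=q^{B_2(v_1)/2}\prod_{n\ge0}(1-q^{n+v_1}e^{2\pi iv_2})\prod_{n\ge1}(1-q^{n-v_1}e^{-2\pi iv_2}),\]
where $B_2$ is the Bernoulli polynomial. Put $\omega_v=(2\pi i)^{-1}d\log g_v$. For an integral matrix $\eta$ of positive determinant, with adjugate $\eta^\sharp$,
\begin{equation}\label{dist}\eta^*\omega_v=\sum_{v'\eta^\sharp=v}\omega_{v'}.\end{equation}
For $\eta\in\operatorname{SL}_2(\Z)$ this is the transformation law, for diagonal $\eta$ it is the distribution relation \cite[Chapter 2]{KL}, and these matrices generate all the others. Let $\beta(x)=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$, and $\beta(x)=0$ for $x\in\Z$. By \cite[Lemma 5]{Br},
\begin{equation}\label{period}\int_0^{i\infty}\operatorname{Re}\omega_v=\beta(v_1)\beta(v_2).\end{equation}

Let $\Gamma\subset\operatorname{SL}_2(\Z[1/\ell])$ be generated by the upper and lower unipotent matrices with off-diagonal entry in $K\Z[1/\ell]$. By Vaserstein's theorem (\cite{Va}, see also \cite{Li}), $\Gamma$ contains the principal congruence subgroup of level $K^2$.

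\begin{proof}[Proof of Proposition \ref{orbit}]
The values of $H$ lie in a finite cyclic group $\Z/r$ with $\ell\nmid r$. Lift $H$ to a locally constant function with values in $\Z$. Choose a power $Q>1$ of $\ell$ with $Q\equiv1\pmod K$. Put $B=4(Q-1)^2$ and $\mathcal R=(r/B)\Z[1/\ell]$.

Let $h$ be a step function of one variable, with mean $h_0$, taking the midpoint value at its jumps. Then
\[h(t)-h_0=-\sum_{k\bmod K}(h(k)-h(k-1))\,\beta(t-k/K).\]
The distribution relation for $\beta$ gives
\[Qh(t)-\sum_{Qt'=t}h(t')=(Q-1)(h(t)-h_0).\]
Apply these formulas in both variables, and average the four forms of the hypothesis. We obtain, for all $t\in T$,
\[\int\sum_{k\in(\Z/K)^2}\nabla H(\gamma;k)\,\beta(k_1/K-\gamma t_1)\,\beta(k_2/K-\gamma t_2)\,d\gamma\in\mathcal R.\]

For $0\ne t\in T$ put
\[\Omega_t=\int\sum_{k\in(\Z/K)^2}\nabla H(\gamma;k)\,\omega_{k/K-\gamma t}\,d\gamma.\]
This is a finite $\Z[1/\ell]$-combination of the $\omega_v$. The row and column sums of $\nabla H$ vanish, so $\Omega_t$ has no residue at the cusps $0$ and $\infty$. By \eqref{period}, $\operatorname{Re}\int_0^\infty\Omega_t\in\mathcal R$.

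Let $\eta\in\Gamma$. A multiple of $\eta$ by a power of $Q$ is integral, congruent to $1$ modulo $K$, and has determinant a power of $\ell$. By \eqref{dist}, $\eta^*\Omega_t$ is a finite sum of forms $\Omega_{t'}$ with $t'\ne0$. Hence $\Omega_t$ has no residue at any point of $\Gamma0\cup\Gamma\infty$, and $\operatorname{Re}\int_{\eta0}^{\eta\infty}\Omega_t\in\mathcal R$. Each generator of $\Gamma$ fixes $0$ or $\infty$, so the paths from $\eta0$ to $\eta\infty$ form a connected graph. Therefore
\[\operatorname{Re}\int_\infty^{\eta\infty}\Omega_t\in\mathcal R\qquad\text{for all }\eta\in\Gamma.\]
By Vaserstein's theorem, $\Gamma$ contains a congruence subgroup $\Gamma'$ of $\operatorname{SL}_2(\Z)$ fixing all the $v$ that occur in $\Omega_t$. The $|g_v|$ are invariant under $\Gamma'$, so the periods of $\Omega_t$ on $\Gamma'$ are real. They thus lie in $\mathcal R$.

We finish with the argument by which Kubert showed that the Siegel units generate the modular units up to $2$-torsion \cite[Chapter 4]{KL}. Replacing $Q$ by a power $Q_1$, with $B$ unchanged, we may assume that $H$ depends only on $\gamma$ modulo $Q_1$. Take $t=((Q_1-1)/(KQ_1),0)$, which has order $Q_1$, and put $q_1=q^{1/(KQ_1)}$. As $\Gamma'$ is finitely generated, for large $j$ the function
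\[\Psi=\exp\Bigl(2\pi i\,\frac{\ell^jB}{r}\int_\infty^\tau\Omega_t\Bigr)\]
is invariant under $\Gamma'$. Its $r$-th power is a product of integral powers of Siegel units and lies in $1+q_1\Z[\zeta][[q_1]]$. So $\Psi$ is a modular unit for a congruence subgroup, with coefficients in $\Q(\zeta)$. Such a function has bounded denominators, and Gauss's lemma then gives $\Psi\in1+q_1\Z[\zeta][[q_1]]$. Hence $d\log\Psi/d\log q_1$ has coefficients in $\Z[\zeta]$.

By the product formula, the coefficient of $q_1^N$ in $d\log g_v/d\log q_1$ is
\[-\sum|a|\,e^{2\pi ibv_2},\]
summed over the integers $a,b$ with $ab=N$ and $a/(KQ_1)\equiv v_1\pmod\Z$. For $v=k/K-\gamma t$, the last condition says that $k_1\equiv a\pmod K$ and $\gamma\equiv a\pmod{Q_1}$. So the coefficient of $q_1^N$ in $d\log\Psi/d\log q_1$ is, up to sign and a power of $\ell$,
\[\frac Br\sum_{ab=N,\ \ell\nmid a}|a|\sum_{k\bmod K}\nabla H(a;a,k)\,\zeta^{bk}.\]
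Its integrality is the assertion.
\end{proof}

\end{document}
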